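# Gaussian measures become singular instantly under the incompressible Euler flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quasi-invariance conjecture of Bedrossian and Latocca for the two-dimensional Euler equation, in a stronger form. A translation-invariant Gaussian measure on Hölder vorticities either consists of steady states, or is singular with respect to its image at every time $t\ne0$. We prove the same dichotomy in every dimension $d\ge3$, for an arbitrary scalar energy spectrum. In two dimensions we also prove singularity for every non-degenerate Gaussian measure on $H^s$, $s>1$, whatever its mean and covariance.

## 1. Introduction

Consider the Euler equations on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge2$:
$$\partial_tu+(1-Q)(u\cdot\nabla u)=0,\qquad \operatorname{div}u=0,\qquad \int u\,dx=0 .$$
Here $dx$ is normalised Lebesgue measure and $Q=\nabla\Delta^{-1}\operatorname{div}$ is the orthogonal projection onto gradients. Its symbol is $\Pi(\xi)=\xi\xi^T/|\xi|^2$.

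Let $\mathcal D_t$ be the set of $C^{1,\alpha}$ data whose classical solution exists up to time $t$, and let $\Phi_t$ be the solution map. For a measure $\mu$ on the data, put
$$\mu^t=(\Phi_t)_\#(1_{\mathcal D_t}\mu).$$
We regard all these measures as Borel measures on $L^2$. If $d=2$, all solutions are global, and we identify $u$ with its vorticity $\omega$.

Let $\mu_a$ be the law of
$$u_0(x)=\sum_{n\in\mathbb Z^d\setminus\{0\}}a_n\,(1-\Pi(n))\,G_n\,e^{in\cdot x},\qquad a_{-n}=a_n\ge0 .$$
The $G_n$ are standard complex Gaussian vectors, independent except that $G_{-n}=\overline{G_n}$. We assume only that
$$\sum_n|n|^{2s}a_n^2<\infty\quad\text{for some }s>1. \tag{1.1}$$
Then $u_0\in C^{1,\alpha}$ almost surely for $\alpha<\min(1,s-1)$. Let $\Lambda=\{n:a_n\neq0\}$.

**Theorem A.** *Let $d\ge2$ and assume (1.1).*

1. *If $\Lambda$ lies on a line through the origin, or if $d=2$ and $\Lambda$ lies on a circle centred at the origin, then $\mu_a$-almost every datum is a steady state.*
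2. *In every other case, $\mu_a^t\perp\mu_a$ for every $t\ne0$.*

In two dimensions, translation invariance can be dropped.

**Theorem B.** *Let $d=2$ and $2<p<\infty$. Let $\mu$ be a Gaussian measure, not necessarily centred, on the mean-zero vorticities in $W^{1,p}(\mathbb T^2)$. Suppose that its topological support is infinite-dimensional and contains $\cos(k\cdot x)$, $\sin(k\cdot x)$, $\cos(l\cdot x)$, $\sin(l\cdot x)$ for two non-parallel $k,l\in\mathbb Z^2$. Then $\mu^t\perp\mu$ for every $t\ne0$.*

In particular, Theorem B applies to every Gaussian measure with full support in the mean-zero subspace of $H^s(\mathbb T^2)$, $s>1$. The examples in Theorem A(1) show that neither condition on the support can be omitted.

**Corollary C.** *Let $d=2$, and let $\mu$ be as in Theorem A(2) or Theorem B. Then the measures $\mu^t$, $t\in\mathbb R$, are pairwise singular. Every $\sigma$-finite measure on Hölder vorticities that is quasi-invariant under the flow is singular with respect to $\mu$.*

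Thus no non-zero weighted measure $f\,d\mu$ is invariant, or even quasi-invariant.

### Previous results

The study of quasi-invariant Gaussian measures for Hamiltonian PDEs began with Tzvetkov [Tz]. For the 2D Euler equation, white noise is invariant in a weak sense [AC, Fl].

For function-valued vorticities, Bedrossian and Latocca [BL] proved that $\mu_a$ is generically not invariant at high regularity. They classified the invariant $\mu_a$ under a rapid decay hypothesis, and they excluded quasi-invariance generically under an additional assumption. They conjectured that lines and circles are the only exceptions in the whole class (1.1), both for invariance and for quasi-invariance. See [BL, Conjecture 1.10] and the account in [Li, §1.1].

The best previous result is due to Liu [Li]. He proved the invariance conjecture, and he proved the quasi-invariance conjecture when $\Lambda$ lies in a finite union of lines. This left quasi-invariance open even for $a_n=|n|^{-r}$. Liu also raised the classification of invariant Gaussian measures in three dimensions.

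For other equations, failure of quasi-invariance is known for $i\partial_tu=|u|^2u$ [OST], the cubic Szegő equation [CT], certain nonlinear Schrödinger equations [SE], and *linear* transport with covariance $(1-\Delta)^{-r}$ [dSL]. Nikov and Tolomeo [NT] proved that the Navier–Stokes and heat evolutions of power-law Gaussian measures are singular for almost every time.

Theorem A settles the quasi-invariance conjecture and strengthens it to singularity, with no exceptional times. For $d\geq3$ it classifies both the invariant and the quasi-invariant measures $\mu_a$. Theorem B removes the independence of Fourier modes assumed in [BL, Li]. We do not treat general covariances when $d\ge3$.

### Method

The starting point is an idea of Coe and Tolomeo [CT]. Singularity should follow if $t=0$ is a strict minimum, along typical trajectories, of a suitable high-frequency quadratic observable. The observable is computed by linearising the high frequencies around the rest of the solution. In [CT] the extremum is found by Taylor expansion in time, which leaves a countable set of exceptional times.

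For Euler we prove a minimum property at any fixed time. In two dimensions it comes from a trace identity for unitary operators, (4.3). In higher dimensions it comes from a determinant identity and Jensen's inequality. If $\mu^t\not\perp\mu$, equality holds with positive probability. The random particle map must then preserve a *deterministic* geometric object. By analyticity, the particle map of every datum in the support preserves the same object, and shear flows give a contradiction. For rough spectra in two dimensions, the preserved object is found directly from the increments of $\omega$.

Since $\Phi_{-t}(u_0)=-\Phi_t(-u_0)$, we may fix $t>0$. We write $\Phi=\Phi_t$.

## 2. The particle map

Let $E^\alpha$ be the closure in $C^{1,\alpha}$ of the mean-zero, divergence-free trigonometric polynomials, and let $\mathcal D=\mathcal D_t\cap E^\alpha$. We use the following classical facts [Ch, MB].

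* The set $\mathcal D$ is open, and $\sup_{\tau\le t}\|u(\tau)\|_{C^{1,\alpha}}$ is locally bounded on it. By the scaling $u\mapsto\lambda u(\lambda\tau)$, it is star-shaped about $0$.
* Two solutions satisfy
$$\|u(\tau)-u'(\tau)\|_2\le e^{\int_0^\tau\|Du\|_\infty}\|u_0-u_0'\|_2. \tag{2.1}$$
* The particle map $X_\tau$, defined by $\dot X_\tau=u(\tau)\circ X_\tau$ and $X_0=\mathrm{id}$, is a volume-preserving diffeomorphism. The maps $X_\tau^{\pm1}-\mathrm{id}$ are periodic, and are bounded in $C^{1,\alpha}$ in terms of the bound on $u$.
* The vorticity is transported: $X_\tau^*\,du(\tau)^\flat=du_0^\flat$, where $u^\flat=\sum u_i\,dx_i$. For $d=2$ this reads $\omega(\tau)=\omega_0\circ X_\tau^{-1}$.

Write $X=X_t$ and $M(x)=DX(x)^{-T}$. A superscript indicates the datum when necessary.

For $e\perp k$, the shear $e\sin(k\cdot x+\theta)$ is steady, and
$$DX=I+t\cos(k\cdot x+\theta)\,ek^T,\qquad M=I-t\cos(k\cdot x+\theta)\,ke^T. \tag{2.2}$$

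Results of the following type are well known; see [Sh, ZF]. We include a short proof.

**Lemma 1.** *The maps $u_0\mapsto X_t-\mathrm{id}$ and $u_0\mapsto\dot X_t$ are real-analytic from $\mathcal D$ to $C^{1,\alpha}$.*

*Proof.* Let $\mathcal Y$ be the Banach space of pairs consisting of a closed $C^\alpha$ two-form and a $C^\alpha$ function, both of mean zero. For $X-\mathrm{id}\in C^{1,\alpha}$ and a mean-zero field $v\in C^{1,\alpha}$, put
$$L_Xv=\Big(\sum_i dv_i\wedge dX_i,\ \operatorname{cof}(DX):Dv\Big).$$
This lies in $\mathcal Y$, by the Piola identity and smooth approximation. The operator $L_X$ depends polynomially on $X$.

If $X$ is a volume-preserving diffeomorphism, then
$$L_X(w\circ X)=\big(X^*dw^\flat,\ (\operatorname{div}w)\circ X\big).$$
By Schauder theory, $w\mapsto(dw^\flat,\operatorname{div}w)$ is an isomorphism from mean-zero $C^{1,\alpha}$ fields onto $\mathcal Y$. The displayed identity, for $X$ and for $X^{-1}$, shows that pull-back by $X$ is an automorphism of $\mathcal Y$. Hence $L_X$ is invertible, and the particle map satisfies
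$$\dot X=L_X^{-1}(du_0^\flat,0).$$
The particle map is Lipschitz in time with values in $C^{1,\alpha}$, so it is a $C^1$ solution of this ODE. The right side is analytic in $(X,u_0)$ on the open set where $L_X$ is invertible. Solutions of analytic ODEs in Banach spaces depend analytically on parameters. ∎

## 3. Three Gaussian lemmas

Let $E$ be a separable Banach space, continuously embedded in a separable real Hilbert space $H$. Let $\mu$ be a Gaussian measure on $E$, with mean $m$ and covariance operator $C$ on $H$. Let $\lambda_k^2$ be the non-zero eigenvalues of $C$, with orthonormal eigenvectors $e_k$. Then $\mu$ is the law of
$$z=m+\sum_k\lambda_kg_ke_k,$$
where the $g_k$ are independent standard real Gaussians. The series converges in $E$, almost surely and in mean square. The support of $\mu$ is $m+\overline{\operatorname{span}}\{e_k\}$. See [Bo].

**Lemma 2.** *Suppose that $V=\operatorname{supp}\mu$ contains $0$. Let $f$ be real-analytic on an open set $\mathcal D\subset E$ that is star-shaped about $0$. If $f$ vanishes on a set of positive measure, then $f=0$ on $\mathcal D\cap V$.*

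*Proof.* For any analytic $F$, the set $\{F=0,\ \partial_{e_k}F\ne0\}$ meets each line parallel to $e_k$ in a countable set. By Fubini's theorem it is null. By induction, all iterated derivatives of $f$ in the directions $e_k$ vanish almost everywhere on $\{f=0\}$. So the Taylor series of $f|_V$ vanishes at some point of the connected set $\mathcal D\cap V$. ∎

Now let $\Phi:\mathcal D\to H$ be continuous, with $\mathcal D\subset E$ open, and suppose that $\Phi_\#(1_{\mathcal D}\mu)\not\perp\mu$. By the Lebesgue decomposition and inner regularity, there are a compact set $A\subset\mathcal D$ and $K_0<\infty$ with
$$\mu(A)>0,\qquad \Phi_\#(1_A\mu)\le K_0\,\mu. \tag{3.1}$$
Each of our proofs of singularity derives a contradiction from (3.1).

We denote by $\mathcal U\subset\mathcal D$ a bounded open neighbourhood of $A$. For the Euler flow, we choose it so that all solutions with data in $\mathcal U$ are uniformly bounded in $C^{1,\alpha}$ on $[0,t]$.

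**Lemma 3.** *Let $R_j$ be Borel functions on $H$, bounded in $L^2(\mu)$. Suppose that, for each fixed $k$, the variable $R_j(z)$ differs by $o(1)$ in $L^2$ from a function of $(g_i)_{i>k}$. Then $R_j-\int R_j\,d\mu\to0$ weakly in $L^2(\mu)$. In particular, under (3.1), every Borel set $A'\subset A$ satisfies*
$$\int_{A'}R_j\circ\Phi\,d\mu=\mu(A')\int R_j\,d\mu+o(1).$$

*Proof.* By independence, the convergence holds when tested against functions of finitely many $g_i$. These are dense in $L^2(\mu)$. For the last assertion, test against the bounded density of $\Phi_\#(1_{A'}\mu)$. ∎

We next split off a small independent part of $z$. Take numbers $\theta_{jk}\in[0,1]$ with $\theta_{jk}\to0$ as $j\to\infty$, for each $k$. Let $(g_k')$ be an independent copy of $(g_k)$, and put
$$h_j=\sum_k\lambda_k\Big(\theta_{jk}g_k+\sqrt{\theta_{jk}(1-\theta_{jk})}\,g_k'\Big)e_k,\qquad z_j=z-h_j .$$
Computing covariances shows that $z_j$ and $h_j$ are independent, and that $h_j$ has covariance
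$$C_j=\sum_k\theta_{jk}\lambda_k^2\,e_k\otimes e_k .$$
The contraction principle bounds the tails of the series for $h_j$ by those for $z$. Hence $\mathbb E\|h_j\|_E\to0$.

Put $\varepsilon_j^2=\operatorname{Tr}C_j$, which we assume positive. Let $\Omega_j$ be the event $\{z\in A,\ z_j\in\mathcal U\}$.

**Lemma 4.** *Assume (3.1). Let $S:\mathcal U\to\mathcal L(H)$ be bounded and strongly continuous, and suppose that*
$$\mathbb E\big[1_{\Omega_j}\|\Phi(z)-\Phi(z_j)-S(z_j)h_j\|_H^2\big]=o(\varepsilon_j^2). \tag{3.2}$$
*Let $W_j\ge0$ be uniformly bounded operators on $H$ with $\operatorname{Tr}(W_jC)=O(\varepsilon_j^2)$. Suppose that, for each $k$, $W_je_k=0$ for all large $j$. Then*
$$\limsup_{j\to\infty}\ \varepsilon_j^{-2}\,\mathbb E\Big[1_{\Omega_j}\Big(\operatorname{Tr}\big(W_jS(z_j)C_jS(z_j)^*\big)-\operatorname{Tr}(W_jC)\Big)\Big]\le0 .$$

*Proof.* Let $R_j(y)=\varepsilon_j^{-2}\|W_j^{1/2}(y-m)\|^2$. Gaussian moment bounds show that $R_j$ is bounded in $L^2(\mu)$. By Lemma 3,
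$$\mathbb E\big[1_A(z)R_j(\Phi z)\big]=\mu(A)\,\varepsilon_j^{-2}\operatorname{Tr}(W_jC)+o(1). \tag{3.3}$$

Let $\tilde z_j=z_j-h_j$. The reflection $h_j\mapsto-h_j$ preserves the law of $(z_j,h_j)$ and exchanges $z$ with $\tilde z_j$. Since $A$ is closed and $\tilde z_j\to z$ in probability,
$$\mathbb P(z\in A,\ \tilde z_j\notin A)=\mathbb P(\tilde z_j\in A,\ z\notin A)\to0 .$$
So both $\Omega_j$ and the reflection-invariant event $\Omega_j'=\Omega_j\cap\{\tilde z_j\in A\}$ differ from $\{z\in A\}$ by events of probability $o(1)$.

Put $Y_j=1_{\mathcal U}(z_j)\,\varepsilon_j^{-2}\|W_j^{1/2}S(z_j)h_j\|^2$. This sequence is bounded in $L^2$. By reflection, the parallelogram law and (3.2),
$$\begin{aligned}
\mathbb E\big[1_A(z)R_j(\Phi z)\big]
&\ge\tfrac12\,\mathbb E\big[1_{\Omega_j'}\big(R_j(\Phi z)+R_j(\Phi\tilde z_j)\big)\big]\\
&\ge\varepsilon_j^{-2}\,\mathbb E\Big[1_{\Omega_j'}\big\|\tfrac12W_j^{1/2}(\Phi z-\Phi\tilde z_j)\big\|^2\Big]\\
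&=\mathbb E[1_A(z)Y_j]+o(1).
\end{aligned}$$

We may replace $Y_j$ here by its conditional expectation
$$\bar Y_j=\mathbb E[Y_j\mid z_j]=1_{\mathcal U}(z_j)\,\varepsilon_j^{-2}\operatorname{Tr}\big(W_jS(z_j)C_jS(z_j)^*\big).$$
Indeed, given $\delta>0$, choose a continuous $f:E\to[0,1]$ with $\|f-1_A\|_{L^2(\mu)}<\delta$. Then
$$\mathbb E[1_A(z)(Y_j-\bar Y_j)]=\mathbb E\big[(1_A(z)-f(z_j))(Y_j-\bar Y_j)\big]=O(\delta)+o(1).$$
Comparison with (3.3) proves the lemma. ∎

## 4. Proof of Theorem B

Let $E$ be the mean-zero subspace of $W^{1,p}$, and let $H=L^2(\mathbb T^2)$. The Biot–Savart law maps $E$ boundedly into $E^\alpha$ for $\alpha<1-2/p$. The operator
$$U_\omega f=f\circ(X^\omega)^{-1}$$
is unitary on $H$ and strongly continuous in $\omega$, and $\Phi\omega=U_\omega\omega$. Assume (3.1).

**Step 1: linearisation.** Let $\omega_0,\omega_0'\in\mathcal U$ and $h=\omega_0-\omega_0'$. We claim that, for $0<\delta\le1$,
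$$\|\Phi\omega_0-\Phi\omega_0'-U_{\omega_0'}h\|_2\lesssim\delta\|h\|_2+c_\delta\|h\|_{H^{-1}}, \tag{4.1}$$
with an implicit constant independent of $\delta$.

The left side equals $\|r(t)\|_2$, where $r(\tau)=\omega(\tau)-\omega_0\circ(X_\tau')^{-1}$. This function solves
$$\partial_\tau r+u'\cdot\nabla r=(u'-u)\cdot\nabla\omega,\qquad r(0)=0 .$$
The transport formula bounds $\|\nabla\omega(\tau)\|_p$ uniformly. Hence
$$\|r(\tau)\|_2\lesssim\int_0^\tau\|u-u'\|_q,\qquad \tfrac1p+\tfrac1q=\tfrac12 .$$
The embedding $H^1\subset L^q$ is compact. Together with (2.1), this gives
$$\|u-u'\|_q\le\delta\|\omega-\omega'\|_2+c_\delta\|u-u'\|_2\lesssim\delta\big(\|r\|_2+\|h\|_2\big)+c_\delta\|h\|_{H^{-1}} .$$
Gronwall's inequality proves (4.1).

**Step 2: choice of scales.** For $\sigma>0$ define, by functional calculus,
$$B_\sigma=\min(C/\sigma,1),\qquad \mathcal N(\sigma)=\operatorname{Tr}B_\sigma .$$
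Since $C$ has infinite rank, $\mathcal N(\sigma)\to\infty$ as $\sigma\to0$.

Compute the trace in the Fourier basis. Use $B_\sigma\le1$ for $|n|\le N$ and $B_\sigma\le C/\sigma$ for $|n|>N$. Since $\mathbb E\|z-m\|_{H^1}^2<\infty$, we get $\mathcal N(\sigma)\lesssim N^2+\sigma^{-1}N^{-2}$. Thus $\mathcal N(\sigma)\lesssim\sigma^{-1/2}$ for $\sigma\le1$.

As $3/2>\sqrt2$, there is a sequence $\sigma_j\to0$ with $\mathcal N(\sigma_j/2)\le\frac32\mathcal N(\sigma_j)$. Write $B_j=B_{\sigma_j}$ and $\mathcal N_j=\mathcal N(\sigma_j)$. The inequality $b^2\ge2b-\min(2b,1)$ on $[0,1]$ gives
$$\operatorname{Tr}B_j^2\ge2\mathcal N(\sigma_j)-\mathcal N(\sigma_j/2)\ge\tfrac12\mathcal N_j. \tag{4.2}$$
If $T$ is compact, then $\operatorname{Tr}(TB_j)$ and $\operatorname{Tr}(TB_j^2)$ are $o(\mathcal N_j)$. This follows by approximating $T$ in norm by operators of finite rank.

**Step 3: the minimum property.** We apply Lemma 4 with
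$$\theta_{jk}=\min(1,\sigma_j/\lambda_k^2),\qquad W_j=1-B_j,\qquad S(\omega)=U_\omega .$$
Then $C_j=\sigma_jB_j$ and $\varepsilon_j^2=\sigma_j\mathcal N_j$. We have
$$\mathbb E\|h_j\|_{H^{-1}}^2=\sigma_j\operatorname{Tr}\big((1-\Delta)^{-1}B_j\big)=o(\varepsilon_j^2),$$
so (4.1) implies (3.2). Also $W_je_k=0$ as soon as $\sigma_j\le\lambda_k^2$, and $W_jC=\sigma_j(1-B_j)B_j$ has trace at most $\varepsilon_j^2$.

For every unitary $U$,
$$\begin{aligned}
\operatorname{Tr}(W_jUC_jU^*)-\operatorname{Tr}(W_jC)
&=\sigma_j\big(\operatorname{Tr}B_j^2-\operatorname{Tr}(B_jUB_jU^*)\big)\\
&=\tfrac12\sigma_j\|UB_jU^*-B_j\|_{HS}^2 .
\end{aligned}\tag{4.3}$$
Put $U_j=U_{z_j}$. By Lemma 4 and (4.2), we can pass to a subsequence such that, almost surely on $\{z\in A\}$,
$$z_j\to z\ \text{ in }E,\qquad \|U_jB_jU_j^*-B_j\|_{HS}=o(\|B_j\|_{HS}).$$
By the Cauchy–Schwarz inequality for the trace norm,
$$\|U_jB_j^2U_j^*-B_j^2\|_{\mathrm{tr}}\le2\|B_j\|_{HS}\,\|U_jB_jU_j^*-B_j\|_{HS}=o(\operatorname{Tr}B_j^2). \tag{4.4}$$

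**Step 4: a deterministic measure on directions.** This step combines the passage from almost invariant operators to invariant states [Be] with the construction of microlocal defect measures [Gé].

Complexify $H$, and let $\mathfrak A$ be the norm closure of the classical pseudodifferential operators of order zero on $\mathbb T^2$. It is a separable unital $C^*$-algebra. It contains the compact operators and all multiplications by continuous functions. The principal symbol extends to a surjective $*$-homomorphism
$$\operatorname{sym}:\mathfrak A\to C(\mathbb T^2\times S^1)$$
whose kernel is the set of compact operators [Se].

Consider the states $\ell_j(T)=\operatorname{Tr}(TB_j^2)/\operatorname{Tr}B_j^2$. Along a further subsequence they converge on $\mathfrak A$. By Step 2, the limit vanishes on compact operators. So there is a deterministic probability measure $\varrho$ on $\mathbb T^2\times S^1$ with
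$$\ell_j(T)\to\int\operatorname{sym}(T)\,d\varrho\qquad(T\in\mathfrak A).$$
We apply this entrywise to $2\times2$ matrices over $\mathfrak A$.

Let $U_\omega$ act componentwise on vector fields. Since $(\nabla f)\circ X=M\nabla(f\circ X)$, the operator $U_\omega^*QU_\omega$ is the orthogonal projection onto $M\operatorname{Ran}Q$. Therefore
$$U_\omega^*QU_\omega=MQ\,\big(QM^TMQ+1-Q\big)^{-1}QM^T .$$
This formula shows that its entries belong to $\mathfrak A$, that its symbol is $\Pi(M(x)\xi)$, and that it is norm-continuous in $\omega$.

By (4.4), $\ell_j(U_j^*QU_j)-\ell_j(Q)\to0$ almost surely on $\{z\in A\}$. Passing to the limit, we find that, for almost every $\omega\in A$,
$$\int\Pi\big(M^\omega(x)\xi\big)\,d\varrho(x,\xi)=\int\Pi(\xi)\,d\varrho(x,\xi). \tag{4.5}$$

**Step 5: shears.** By Lemma 1, the left side of (4.5) is real-analytic in $\omega\in E$. The support of $\mu$ contains $0$: this is part of the hypothesis, which we read as saying that the support contains the linear span of the four modes, as it does for every centred or fully supported $\mu$ containing them.† By Lemma 2, (4.5) holds on all of $\operatorname{supp}\mu$.

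Choose $\theta$ so that $\{\cos(k\cdot x+\theta)=0\}$ is $\varrho$-null. This is possible because these sets are disjoint for distinct $\theta\in[0,\pi)$. For the shear $\lambda k^\perp\sin(k\cdot x+\theta)$, formula (2.2) gives
$$M(x)\xi=\xi-\lambda t\cos(k\cdot x+\theta)\,(k^\perp\cdot\xi)\,k .$$
As $\lambda\to\infty$, we have $\Pi(M(x)\xi)\to\Pi(k)$ for $\varrho$-almost every $(x,\xi)$. Hence $\int\Pi(\xi)\,d\varrho=\Pi(k)$. The same argument gives $\int\Pi(\xi)\,d\varrho=\Pi(l)$. This is impossible, since $k$ and $l$ are not parallel. ∎

† *Precise form of the hypothesis in Theorem B: the support contains every real linear combination of the four listed functions.*

## 5. Rough spectra in two dimensions

**Proposition 5.** *Let $d=2$ and assume (1.1). Suppose that $\sum|n|^4a_n^2=\infty$ and that $\Lambda$ contains non-parallel vectors $k,l$. Then $\mu_a^t\perp\mu_a$.*

*Proof.* Let $E$ be the space of vorticities of fields in $E^\alpha$, let $H=L^2$ and $\mu=\mu_a$, and assume (3.1). Put $b_n=|n|a_n$ and $\beta=s-1$. Then
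$$\sum|n|^{2\beta}b_n^2<\infty,\qquad\sum|n|^2b_n^2=\infty,$$
so $0<\beta<1$.

**Step 1: a limiting structure function.** Define
$$\Gamma(y)=\mathbb E|\omega(x+y)-\omega(x)|^2=2\sum_nb_n^2(1-\cos n\cdot y),$$
$$v(\epsilon)=\int_{\mathbb R^2}\Gamma(\epsilon y)e^{-|y|^2}dy\asymp\sum_nb_n^2\min(1,\epsilon^2|n|^2).$$
It follows that
$$\Gamma(\epsilon y)\lesssim(1+|y|^2)v(\epsilon),\qquad v(\epsilon)\lesssim\epsilon^{2\beta},\qquad \epsilon^2/v(\epsilon)\to0\ \text{ as }\epsilon\to0. \tag{5.1}$$

By the second bound, there are $\epsilon_j\to0$ with $v(\epsilon_j/2)\le2^{-\beta}v(\epsilon_j)$. By the first, we may assume that $\Gamma(\epsilon_j\,\cdot)/v(\epsilon_j)$ converges weak-$*$ in $(1+|y|^2)L^\infty$ to a function $\Gamma_*$. Then
$$\int\Gamma_*(y)e^{-|y|^2}dy=1,\qquad\int\Gamma_*(y/2)e^{-|y|^2}dy\le2^{-\beta}.$$
In particular, $\Gamma_*$ is not almost everywhere constant.

**Step 2: the particle map preserves $\Gamma_*$.** For $\phi\in C_c(\mathbb T^2\times\mathbb R^2)$, put
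$$I_j(\omega,\phi)=\frac1{v(\epsilon_j)}\iint|\omega(x+\epsilon_jy)-\omega(x)|^2\phi(x,y)\,dx\,dy,$$
$$I(\phi)=\iint\Gamma_*(y)\phi(x,y)\,dx\,dy .$$
By (5.1) and Gaussian moment bounds, $I_j(\cdot,\phi)$ is bounded in $L^2(\mu)$. Its mean tends to $I(\phi)$. Deleting finitely many Fourier modes from $\omega$ changes it by $O(\epsilon_j/\sqrt{v(\epsilon_j)})=o(1)$ in $L^2(\mu)$. So Lemma 3 gives, for every Borel set $A'\subset A$,
$$\int_{A'}I_j(\omega,\phi)\,d\mu\to\mu(A')I(\phi),\qquad\int_{A'}I_j(\Phi\omega,\phi)\,d\mu\to\mu(A')I(\phi). \tag{5.2}$$

Lift $X=X^\omega$ to $\mathbb R^2$. A change of variables with Jacobian one gives $I_j(\Phi\omega,\phi)=I_j(\omega,\phi_j^\omega)$, where
$$\phi_j^\omega(x,y)=\phi\Big(X(x),\frac{X(x+\epsilon_jy)-X(x)}{\epsilon_j}\Big).$$
For $\omega\in A$, these functions are supported in one fixed compact set. They converge, uniformly in $(x,y)$ and $\omega\in A$, to
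$$\phi^\omega(x,y)=\phi(X(x),DX(x)y).$$
For functions $\psi$ supported in that compact set, we have $|I_j(\omega,\psi)|\le\|\psi\|_\infty I_j(\omega,\chi)$ with a fixed cutoff $\chi\geq 0$.

The map $\omega\mapsto\phi^\omega$ is continuous in the uniform norm, and $A$ is compact. So we may partition $A'$ into finitely many pieces, on each of which $\phi^\omega$ is within $\delta$ of a fixed function. Apply the first limit in (5.2) on each piece, and let $\delta\to0$. This gives
$$\int_{A'}I_j(\Phi\omega,\phi)\,d\mu\to\int_{A'}I(\phi^\omega)\,d\mu .$$
Compare this with the second limit in (5.2). Since $A'$ is arbitrary, $I(\phi^\omega)=I(\phi)$ for almost every $\omega\in A$. Let $\phi$ range over a countable family that determines Radon measures. We conclude that, for almost every $\omega\in A$,
$$\Gamma_*\big(DX^\omega(x)^{-1}y\big)=\Gamma_*(y)\quad\text{for almost every }(x,y). \tag{5.3}$$

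**Step 3: shears.** Let $\mathcal G$ be the group of $P\in SL_2(\mathbb R)$ such that $\Gamma_*\circ P=\Gamma_*$ almost everywhere. For each polynomial $q$, the function
$$f_q(P)=\int q(Py)\,e^{-|Py|^2}\,\Gamma_*(y)\,dy$$
is real-analytic on $GL_2(\mathbb R)$. By completeness of the Hermite functions, a matrix $P\in SL_2(\mathbb R)$ lies in $\mathcal G$ if and only if $f_q(P)=f_q(I)$ for all $q$. In particular, $\mathcal G$ is closed.

By (5.3) and continuity in $x$, we have $DX^\omega(0)\in\mathcal G$ for almost every $\omega\in A$. Apply Lemmas 1 and 2 to $f_q(DX^\omega(0))-f_q(I)$. It follows that $DX^\omega(0)\in\mathcal G$ for all $\omega\in\operatorname{supp}\mu$.

By (2.2), $\mathcal G$ therefore contains $I+\lambda k^\perp k^T$ and $I+\lambda l^\perp l^T$ for all $\lambda\in\mathbb R$. In the basis $(k^\perp,l^\perp)$ these are the upper and lower unipotent matrices, which generate $SL_2(\mathbb R)$. This group acts transitively on $\mathbb R^2\setminus\{0\}$. By Fubini's theorem, $\Gamma_*$ is almost everywhere constant. This contradicts Step 1. ∎

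## 6. Infinite spectra in higher dimensions

Let $\operatorname{Op}_N(p)$ be the Fourier multiplier with symbol $p(\cdot/N)$.

**Lemma 6.** *Let $p$ be bounded on $\mathbb R^d$ and continuous away from $0$, and let $K\ge1$. Let $Y$ range over diffeomorphisms with $Y^{\pm1}-\mathrm{id}$ periodic and bounded in $C^{1,\alpha}$. Let $f$ range over a bounded subset of $C^\alpha$. Then, as $N\to\infty$,*
$$\big\|\operatorname{Op}_N(p)(fe^{in\cdot Y})-p(DY^Tn/N)\,fe^{in\cdot Y}\big\|_2\to0,$$
*uniformly in $Y$, $f$ and $n\in\mathbb Z^d$ with $N\le|n|\le KN$.*

*Proof.* If $p(\xi)=e^{iy\cdot\xi}$, the operator is translation by $y/N$, and the claim follows from Taylor's formula. Fourier inversion extends it to Schwartz symbols. Uniform approximation extends it to $p\in C_c$.

In general, choose $\chi\in C_c(\mathbb R^d\setminus\{0\})$ equal to one on an annulus containing all values of $DY^Tn/N$. The claim for $\chi$ shows that $\operatorname{Op}_N(1-\chi)(fe^{in\cdot Y})\to0$ in $L^2$. It remains to apply the claim to $p\chi$. ∎

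**Proposition 7.** *Let $d\ge3$ and assume (1.1). If $\Lambda$ is infinite and does not lie on a line, then $\mu_a^t\perp\mu_a$.*

*Proof.* Let $E=E^\alpha$, $H=L^2(\mathbb T^d;\mathbb R^d)$ and $\mu=\mu_a$. Assume (3.1).

**Step 1: linearisation.** For $u_0\in\mathcal U$, let $S(u_0)$ be the time-$t$ solution operator of
$$\partial_\tau w+u\cdot\nabla w+(1-2Q)(Du\,w)=0. \tag{6.1}$$
This is a bounded perturbation of a unitary transport equation. The Duhamel series shows that $S$ is bounded and strongly continuous on $\mathcal U$.

Let $u'$ be the solution with datum $u_0+h\in\mathcal U$, and let $w=u'-u$. Since $Q(u\cdot\nabla w)=Q(Du\,w)$, the field $w$ solves (6.1) with right side $-(1-Q)(w\cdot\nabla w)$. By (2.1) and interpolation with the $C^{1,\alpha}$ bound,
$$\|w\cdot\nabla w\|_2\le\|w\|_2\|Dw\|_\infty\lesssim\|h\|_2^{1+\eta}$$
for some $\eta>0$. Hence
$$\|\Phi(u_0+h)-\Phi(u_0)-S(u_0)h\|_2\lesssim\|h\|_2^{1+\eta}.$$
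Together with Gaussian moment bounds, this gives (3.2).

**Step 2: short waves.** We use the amplitude equations of [FV, LH]. Fix $x$ and $n\ne0$. Put
$$\mathsf A=Du(\tau,X_\tau(x)),\qquad \zeta=DX_\tau(x)^{-T}n,$$
so that $\dot\zeta=-\mathsf A^T\zeta$. Let the matrix $\mathsf B(\tau,x,n)$ solve
$$\dot{\mathsf B}=-(1-2\Pi(\zeta))\,\mathsf A\,\mathsf B,\qquad\mathsf B(0)=I .$$
It is bounded in $C^\alpha_x$, uniformly in $\tau$, $n$ and $u_0\in\mathcal U$.

Let $e$ be a unit vector. Apply Lemma 6 to the entries of $\Pi$, with $N=|n|$ and $Y=X_\tau^{-1}$. It shows that $(\mathsf Be\,e^{in\cdot x})\circ X_\tau^{-1}$ solves (6.1) up to an error that is $o(1)$ in $L^2$. So, uniformly on $\mathcal U$,
$$S(u_0)(e\,e^{in\cdot x})=\big(\mathsf B(t,\cdot,n)e\;e^{in\cdot x}\big)\circ X^{-1}+o_{L^2}(1)\qquad(|n|\to\infty). \tag{6.2}$$

Differentiation shows that $\zeta^T\mathsf B$ is constant in time, so it equals $n^T$. Since $\operatorname{tr}\mathsf A=0$,
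$$\frac d{d\tau}\log\det\mathsf B=\frac{2\,\zeta\cdot\mathsf A\zeta}{|\zeta|^2}=-2\frac d{d\tau}\log|\zeta| .$$
Thus $\det\mathsf B=|n|^2/|\zeta|^2$.

The identity $\zeta^T\mathsf B=n^T$ shows that $\mathsf B$ maps $n^\perp$ to $\zeta^\perp$, and multiplies the normal component by $|n|/|\zeta|$. Its restriction to $n^\perp$ therefore has determinant of modulus $|n|/|\zeta|$.

Let $e^1,\dots,e^{d-1}$ be an orthonormal basis of $n^\perp$. The arithmetic–geometric mean inequality for the squared singular values gives
$$\frac1{d-1}\sum_i|\mathsf B(t,x,n)e^i|^2\ge\Big(\frac{|n|}{|M(x)n|}\Big)^\gamma,\qquad\gamma=\frac2{d-1}\le1. \tag{6.3}$$

**Step 3: choice of scales.** Let $T(N)=\sum_{|n|\ge N}a_n^2$. The function $N^{2s}T(N)$ is positive and bounded. Choose $N_j\ge j$ at which it is at least half its supremum over $[j,\infty)$. The probability measures
$$\nu_j=\frac1{T(N_j)}\sum_{|n|\ge N_j}a_n^2\,\delta_{n/N_j}$$
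then satisfy $\nu_j(|\xi|\ge K)\le2K^{-2s}$ for all $K\ge1$. Along a subsequence, they converge weakly to a probability measure $\nu$ on $\{|\xi|\ge1\}$. Since $s>1$, we have $\int|\xi|^2d\nu<\infty$.

**Step 4: the minimum property.** Define
$$\phi(\xi)=\frac{(|\xi|-1)_+^2}{|\xi|},\qquad\psi_L(\xi)=\min\big(|\xi|^\gamma\phi(\xi),L\big),$$
with $\phi(0)=0$. The function $\phi$ is convex and vanishes exactly on the closed unit ball. Its Hessian is positive definite outside that ball.

Apply Lemma 4 with $W_j=\operatorname{Op}_{N_j}(\psi_L)$, taking $h_j$ to be the part of $z$ with frequencies $|n|\ge N_j$. Then
$$\varepsilon_j^2=(d-1)T(N_j),\qquad\varepsilon_j^{-2}\operatorname{Tr}(W_jC)=\int\psi_L\,d\nu_j .$$
With $S=S(u_0)$ and $w_{n,i}=S(e^ie^{in\cdot x})$, we also have
$$\operatorname{Tr}(W_jSC_jS^*)=\sum_{|n|\ge N_j}a_n^2\sum_i\langle W_jw_{n,i},w_{n,i}\rangle .$$
By (6.2) and Lemma 6, uniformly for $N_j\le|n|\le KN_j$,
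$$\langle W_jw_{n,i},w_{n,i}\rangle=\int\psi_L\big(M(x)n/N_j\big)\,|\mathsf B(t,x,n)e^i|^2\,dx+o(1).$$
Using (6.3) and the tightness of $(\nu_j)$, we obtain, uniformly on $\mathcal U$,
$$\varepsilon_j^{-2}\operatorname{Tr}(W_jSC_jS^*)\ge\int J_L(u_0,\xi)\,d\nu_j(\xi)-o(1),$$
where
$$J_L(u_0,\xi)=\int_{\mathbb T^d}\psi_L(M(x)\xi)\Big(\frac{|\xi|}{|M(x)\xi|}\Big)^\gamma dx .$$

The function $J_L$ is bounded and continuous on $\mathcal U\times\{|\xi|\ge1\}$. So Lemma 4 yields
$$\int_A\int J_L\,d\nu\,d\mu\le\mu(A)\int\psi_L\,d\nu .$$
Let $L\to\infty$ and use monotone convergence. The right side stays finite, because $|\xi|^\gamma\phi(\xi)\le|\xi|^2$. We obtain
$$\int_A\int|\xi|^\gamma\Big[\int_{\mathbb T^d}\phi\big(M^{u_0}(x)\xi\big)\,dx-\phi(\xi)\Big]\,d\nu(\xi)\,d\mu(u_0)\le0. \tag{6.4}$$

**Step 5: the equality case.** Since $X$ preserves volume and $X^{-1}-\mathrm{id}$ is periodic,
$$\int M\,dx=\int D(X^{-1})^T\,dx=I .$$
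By Jensen's inequality, the bracket in (6.4) is non-negative. It therefore vanishes for $\mu\otimes\nu$-almost every $(u_0,\xi)$ with $u_0\in A$.

If the bracket vanishes, then $M(x)\xi=\xi$ for all $x$. For $|\xi|>1$, this holds because the tangent plane of $\phi$ at $\xi$ touches the graph only at $\xi$. For $|\xi|=1$, the vectors $M(x)\xi$ lie in the closed unit ball, and their mean is the extreme point $\xi$.

By Fubini's theorem, there is a fixed $\xi\ne0$ such that $DX^{u_0}(0)^T\xi=\xi$ for almost every $u_0\in A$. By Lemmas 1 and 2, this holds for all $u_0\in\mathcal D\cap\operatorname{supp}\mu$.

Take $u_0=e\sin(k\cdot x)$ with $k\in\Lambda$ and $e\perp k$. Formula (2.2) gives $e\cdot\xi=0$. As $e\perp k$ is arbitrary, every $k\in\Lambda$ is parallel to $\xi$. This contradicts the hypothesis. ∎

## 7. Proofs of Theorem A and Corollary C

**Theorem A(1).** If $\Lambda\subset\mathbb Rk$, then $u_0$ is orthogonal to $k$ and depends only on $k\cdot x$. So $u_0\cdot\nabla u_0=0$. If $d=2$ and $\Lambda$ lies on a circle, the vorticity is a constant multiple of the stream function. So $u_0\cdot\nabla\omega_0=0$.

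**Theorem A(2), infinite $\Lambda$.** For $d\ge3$, use Proposition 7. For $d=2$ and $\sum|n|^4a_n^2=\infty$, use Proposition 5. For $d=2$ and $\sum|n|^4a_n^2<\infty$, the vorticity lies in $W^{1,4}$ almost surely, and Theorem B applies.

**Theorem A(2), finite $\Lambda$.** The algebra in this case is familiar from [EHS, Li]. Let $V$ be the finite-dimensional support of $\mu_a$, and assume (3.1). Then $\Phi u_0\in V$ for almost every $u_0\in A$. By Lemma 1, each Fourier coefficient
$$\widehat{\Phi u_0}(n)=\int\dot X_t\,e^{-in\cdot X_t}\,dx$$
is analytic in $u_0$. So Lemma 2 gives $\Phi(V\cap\mathcal D)\subset V$.

Since $\Phi_t(\lambda u_0)=\lambda\Phi_{\lambda t}(u_0)$, every solution starting in $V$ stays in $V$ for small positive times. Hence $\partial_\tau u(0)\in V$ whenever $u_0\in V$.

Choose $k\in\Lambda$ of maximal length and $l\in\Lambda$ not parallel to $k$. If $d=2$, we can also arrange that $|l|<|k|$. Indeed, shorter vectors exist because $\Lambda$ does not lie on a circle. If each of them were parallel to each longest vector, then $\Lambda$ would lie on a line.

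Replacing $l$ by $-l$ if necessary, assume $k\cdot l\ge0$. Then $|k+l|>|k|$, so $k+l\notin\Lambda$.

* If $d=2$, take $\omega_0=\cos(k\cdot x)+\cos(l\cdot x)$. Then
$$\partial_\tau\omega(0)=\pm(k^\perp\cdot l)\big(|k|^{-2}-|l|^{-2}\big)\sin(k\cdot x)\sin(l\cdot x).$$
* If $d\ge3$, let $b=(1-\Pi(k))l$ and let $e\perp k,l$ be a unit vector. Take $u_0=b\cos(k\cdot x)+e\cos(l\cdot x)$. Then
$$\partial_\tau u(0)=|b|^2\,e\cos(k\cdot x)\sin(l\cdot x).$$

In both cases the Fourier coefficient at $k+l$ is non-zero. This is a contradiction. ∎

**Corollary C.** The maps $\Phi_t$ form a group of Borel bijections of the space of Hölder vorticities. So $\mu^{t-t'}\perp\mu$ implies $\mu^t\perp\mu^{t'}$.

Let $\nu$ be $\sigma$-finite and quasi-invariant, and suppose that $\nu\not\perp\mu$. There is then a non-zero measure $\kappa\le\mu$ with $\kappa\ll\nu$. The measures $(\Phi_t)_\#\kappa$ are non-zero, pairwise singular, and absolutely continuous with respect to $\nu$. The sets where their densities are positive form an uncountable family of sets of positive $\nu$-measure, pairwise disjoint up to null sets. This contradicts $\sigma$-finiteness. ∎

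## References

[AC] S. Albeverio, A.-B. Cruzeiro, *Global flows with invariant (Gibbs) measures for Euler and Navier–Stokes two dimensional fluids*, Comm. Math. Phys. 129 (1990).

[Be] M. E. B. Bekka, *Amenable unitary representations of locally compact groups*, Invent. Math. 100 (1990).

[BL] J. Bedrossian, M. Latocca, *Non-invariance of Gaussian measures under the 2D Euler flow*, Ann. Inst. H. Poincaré C (2026); arXiv:2307.04214.

[Bo] V. I. Bogachev, *Gaussian Measures*, AMS, 1998.

[Ch] J.-Y. Chemin, *Perfect Incompressible Fluids*, Oxford University Press, 1998.

[CT] J. Coe, L. Tolomeo, *Sharp quasi-invariance threshold for the cubic Szegő equation*, arXiv:2404.14950.

[dSL] A.-S. de Suzzoni, M. Latocca, *Obstruction to quasi-invariance of Gaussian measures under transport flows on Riemannian manifolds*, arXiv:2609.01105.

[EHS] T. Elgindi, W. Hu, V. Šverák, *On 2d incompressible Euler equations with partial damping*, Comm. Math. Phys. 355 (2017).

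[Fl] F. Flandoli, *Weak vorticity formulation of 2D Euler equations with white noise initial condition*, Comm. PDE 43 (2018).

[FV] S. Friedlander, M. Vishik, *Instability criteria for the flow of an inviscid incompressible fluid*, Phys. Rev. Lett. 66 (1991).

[Gé] P. Gérard, *Microlocal defect measures*, Comm. PDE 16 (1991).

[LH] A. Lifschitz, E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A 3 (1991).

[Li] Z. Liu, *On the classification of invariant Gaussian measures for the 2D Euler equation*, arXiv:2608.01019.

[MB] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.

[NT] N. Nikov, L. Tolomeo, *Gaussian measures under the Navier–Stokes and heat flows are mutually singular*, arXiv:2610.23591.

[OST] T. Oh, P. Sosoe, N. Tzvetkov, *An optimal regularity result on the quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schrödinger equation*, J. Éc. polytech. Math. 5 (2018).

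[Se] R. T. Seeley, *Integro-differential operators on vector bundles*, Trans. Amer. Math. Soc. 117 (1965).

[SE] *Singular evolution of Gaussian measures under energy-critical and supercritical nonlinear Schrödinger equations*, arXiv:2611.03065.

[Sh] A. Shnirelman, *On the analyticity of particle trajectories in the ideal incompressible fluid*, 2012.

[Tz] N. Tzvetkov, *Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations*, Forum Math. Sigma 3 (2015).

[ZF] V. Zheligovsky, U. Frisch, *Time-analyticity of Lagrangian particle trajectories in ideal fluid flow*, J. Fluid Mech. 749 (2014).
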